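\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,fullpage,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{conj}{Conjecture}
\newtheorem{theointro}{Theorem}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}{Proposition}[subsection]
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pr}{pr}
\newcommand{\geom}{\mathrm{geom}}
\newcommand{\elli}{\mathrm{ell}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pf}{\noindent\underline{Proof}: }
\newcommand{\eop}{$\blacksquare$\par\vspace{2mm}}

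\title{On representations of $GL_n$ distinguished by orthogonal groups and a conjecture of Jacquet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the local form of Jacquet's conjecture on orthogonal periods for all generic representations of $GL_n$ over any $p$-adic field: such a representation is distinguished by an orthogonal group exactly when it comes from the metaplectic double cover. The proof rests on a character formula for the difference between the multiplicities of two pure inner forms. For a square-integrable lift, this difference equals the number of independent Whittaker functionals of its metaplectic preimage.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Fix a finite extension $F$ of $\mathbf{Q}_p$, where $p$ is any prime, and write $G_n:=GL_n(F)$. A nondegenerate quadratic space $V$ of dimension $n$ over $F$ defines a subgroup $O(V)\subset G_n$ up to conjugacy. For a smooth complex representation $\pi$ of $G_n$ of finite length, put
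$$m(\pi,V):=\dim\Hom_{O(V)}(\pi,\mathbf{C}).$$
This number is finite (\cite{Del} Theorem 4.5), and $\pi$ is {\it distinguished} by $O(V)$ if it is nonzero. The variety $O_n\backslash GL_n$ has spherical roots of type $N$, so the conjectures of Sakellaridis and Venkatesh \cite{SV} do not apply to it. In 1991, Jacquet \cite{Jac} proposed that its spectrum is governed by the metaplectic double cover: the cuspidal automorphic representations with a nonzero orthogonal period should be those that are lifted from this cover.

The local lifting was constructed by Flicker and Kazhdan \cite{FK}. An irreducible essentially square-integrable representation $\delta$ of $G_n$ is a lift if and only if its central character satisfies $\omega_\delta(-1)=1$. Any irreducible generic representation is a product $\pi=\delta_1\times\dots\times\delta_r$ of essentially square-integrable ones, and it is called a {\it metaplectic lift} (`metic' in \cite{FK}) if every $\delta_i$ is a lift. The local counterpart of Jacquet's conjecture is discussed in \cite{HL}, \cite{Zou1} and \cite{Tak}. For generic representations, which include all local components of cusp forms, it reads as follows.

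\begin{conj}\label{conj}
An irreducible generic representation of $G_n$ is distinguished by an orthogonal group if and only if it is a metaplectic lift. In that case it is distinguished by the split orthogonal group.
\end{conj}

\noindent For $n=2$ this can be read off from Waldspurger's work \cite{Wal4}. For larger $n$, the earlier results on square-integrable representations that we know of assume $p\neq 2$. Hakim--Mao \cite{HM}, Hakim--Lansky \cite{HL} and Hakim \cite{Hak} treated depth zero and tame supercuspidal representations, Zou \cite{Zou1} treated all supercuspidal representations, and Wang--Zou \cite{WZ} treated the Steinberg representation. These works rely on explicit models of the representations. Our first result needs no restriction on $p$ or on the cuspidal support (see Theorem \ref{theo Jacquet}).

\begin{theointro}\label{intro Jacquet}
Conjecture \ref{conj} holds for every $n$ and every $p$-adic field $F$.
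\end{theointro}

The link with the metaplectic group can be made quantitative. Let $V^+$ be the split space of dimension $n$, that is a sum of hyperbolic planes together with the line $\langle 1\rangle$ if $n$ is odd. For $n\geqslant 3$, let $V^-$ be the other space with the same dimension and discriminant. For $n\leqslant 2$, terms involving $V^-$ are to be read as $0$. We prove (see Theorem \ref{theo Whittaker}):

\begin{theointro}\label{intro Whittaker}
Let $\widetilde{\delta}$ be a genuine irreducible square-integrable representation of the metaplectic double cover of $G_n$, let $\Wh(\widetilde{\delta})$ be its space of Whittaker functionals and let $\delta$ be its lift to $G_n$. Then
$$m(\delta,V^+)-m(\delta,V^-)=\dim\Wh(\widetilde{\delta})\geqslant 1.$$
\end{theointro}

\noindent Both theorems come from the following formula (see Theorem \ref{theo formula}). Here $\Theta_\pi$ is the Harish-Chandra character, $D$ is the Weyl discriminant and $N:=[F^\times:F^{\times 2}]$.

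\begin{theointro}\label{intro formula}
For every irreducible generic representation $\pi$ of $G_n$ we have
$$m(\pi,V^+)-m(\pi,V^-)=\frac{N^{\lfloor n/2\rfloor}}{2^n\, n!}\,\lim_{t\to 1}\sum_{\epsilon\in\{\pm1\}^n}D(\epsilon t)^{1/2}\Theta_\pi(\epsilon t)$$
where $t$ runs over the regular diagonal matrices.
\end{theointro}

\noindent Genericity cannot be dropped from Theorem \ref{intro Jacquet}. Proposition \ref{prop example} gives an irreducible representation of $G_4$ whose Langlands data are metaplectic lifts and which no orthogonal group distinguishes. We do not address the global conjecture, and we do not compute $m(\pi,V^+)$ and $m(\pi,V^-)$ separately.

\vspace{2mm}

The idea behind the proof is taken from Beuzart-Plessis' work on Galois pairs \cite{BP}. He writes the multiplicity as an integral of $D^H\Theta_\pi$ over the elliptic conjugacy classes of the subgroup $H$, and he compares inner forms by counting classes inside a stable class. That integral formula needs an inequality between the Weyl discriminants of the two groups, which fails for $O_n\subset GL_n$; see \cite{BW}. Wan \cite{Wan} has conjectured which singular terms should be added in general. We do not determine these terms. Instead we argue in three steps.

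\begin{itemize}
\item We express $m(\pi,V)$ as a linear form $J_V(\Theta_\pi)$ in the restriction of $\Theta_\pi$ to compact elements. These restrictions span an algebra $\cR$ under parabolic induction. If $\gamma(V)$ is the Weil index of $V$, then $\sum_V\gamma(V)J_V$ is a character of this algebra.

\item The algebra $\cR$ is generated by the locally constant functions $u$ of the characteristic polynomial. For these, the formula of \cite{BP} holds with no correction:
$$J_V(u)=\int_{\Gamma_{\elli}(O(V))}D^{O(V)}(h)u(h)\,dh.$$

\item In the sum over $V$ weighted by $\gamma(V)$, the classes with a given characteristic polynomial cancel, unless this polynomial divides $X^2-1$. So only generators of degree $1$ and $2$ contribute, and this determines the character.
\end{itemize}

\noindent Several other ideas are borrowed. The definition of $J_V$ uses the coefficient systems of Schneider--Stuhler \cite{SS} and Meyer--Solleveld \cite{MS}, in line with Prasad's proposal to view multiplicities as Euler characteristics \cite{Pra}. Cancellation between pure inner forms is the mechanism of Waldspurger's work on the Gross--Prasad conjecture \cite{Wal2}. Wan \cite{Wan} uses parabolic induction to obtain a multiplicity formula for $SO_n(\mathbf{R})\subset GL_n(\mathbf{R})$.

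The paper has five parts. The first fixes notation and finds generators of $\cR$. The second defines the distributions whose limit is $J_V$. The third relates them to multiplicities, and the fourth computes their weighted sum. The last part proves the three theorems above and gives the example in $G_4$.

\section{Preliminaries}

\subsection{Groups and notations}

Let $\cO$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q=|\varpi|^{-1}$ the cardinality of the residue field. We fix a nontrivial character $\psi$ of $F$. Recall that $N=4|2|^{-1}$. If $g\in G_n$ has eigenvalues $\lambda_1,\dots,\lambda_n$, then $D(g):=\prod_{i\neq j}|1-\lambda_i/\lambda_j|$.

Let $\cP_n$ be the compact space of monic polynomials of degree $n$ in $\cO[X]$ whose constant term is a unit. Let $G_n^c$ be the set of elements of $G_n$ with characteristic polynomial in $\cP_n$. It is open and contains all compact subgroups. We identify the invariant functions on the regular semisimple part of $G_n^c$ with the functions on the set of separable $P\in\cP_n$. Then $D(P)$ is the absolute value of the discriminant of $P$.

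For a closed subgroup $H\subset G_n$ and a smooth representation $\pi$ of $H$, we write $\pi_H$ for the coinvariants and $H_i(H,\pi)$ for their derived functors. Thus $m(\pi,V)=\dim\pi_{O(V)}$.

\subsection{Quadratic spaces}

Quadratic spaces are nondegenerate, and sums over them run over isometry classes. We write $aV$ for the space $V$ with its form multiplied by $a\in F^\times$. Let $\gamma(V)$ be the Weil index of $x\mapsto\psi((x,x))$. We use the following classical facts (see \cite{Weil}).

\begin{itemize}
\item We have $\gamma(V_1\oplus V_2)=\gamma(V_1)\gamma(V_2)$, and $\gamma=1$ on the hyperbolic plane.
\item For a given dimension and discriminant there are exactly two spaces, except that a line or a hyperbolic plane is alone. The two spaces have opposite Weil indices.
\item If $V$ has even dimension and signed discriminant $d$, then
\begin{equation}\label{eq scaling}
\gamma(aV)=(a,d)_F\,\gamma(V)
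\end{equation}
where $(.,.)_F$ is the Hilbert symbol.
\end{itemize}

\noindent Set $\gamma_0:=\sum_{a\in F^\times/F^{\times2}}\gamma(\langle a\rangle)$.

\begin{lem}\label{lem Weil}
Let $\mu$ be a function on the classes of $n$-dimensional spaces such that $\mu(aV)=\mu(V)$ for all $a$ and $V$. Then
$$\sum_{\dim V=n}\gamma(V)\mu(V)=\gamma_0^{\,n-2\lfloor n/2\rfloor}\left(\mu(V^+)-\mu(V^-)\right).$$
Moreover $\gamma_0^2=N$.
\end{lem}

\pf If $n$ is even, the spaces with a given signed discriminant $d\neq1$ cancel by (\ref{eq scaling}), and $\gamma(V^\pm)=\pm1$. If $n$ is odd, the classes are the $aV^\pm$ for $a\in F^\times/F^{\times2}$, and $\gamma(aV^\pm)=\pm\gamma(\langle a\rangle)$. This gives the first claim. Now take $n=2$ and let $\mu(V)$ be the number of pairs of square classes $(a,b)$ with $\langle a,b\rangle\simeq V$. The left side is $\gamma_0^2$, and $\mu(V^+)=N$. \eop

\subsection{Representations}

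We write $\times$ for normalized parabolic induction and $\nu:=|\det|$. For $\delta$ irreducible and essentially square-integrable, let $e(\delta)$ be the real number such that $\delta\nu^{-e(\delta)}$ is unitary. A {\it standard module} is a product $\delta_1\times\dots\times\delta_r$ of such representations with $e(\delta_1)\geqslant\dots\geqslant e(\delta_r)$. Standard modules span the Grothendieck group, and every irreducible generic representation is a standard module (\cite{Zel} Theorem 9.7). The irreducible tempered representations are the standard modules with all $e(\delta_i)=0$.

\begin{lem}\label{lem exponents}
Let $\pi=\delta_1\times\dots\times\delta_r$ be a standard module of $G_n$ and let $1\leqslant a\leqslant n$. On the normalized Jacquet module of type $(a,n-a)$, the eigenvalues of $\mathrm{diag}(\varpi 1_a,1_{n-a})$ have absolute value at most $q^{-ae(\delta_r)}$. On that of type $(n-a,a)$, the eigenvalues of $\mathrm{diag}(1_{n-a},\varpi^{-1}1_a)$ have absolute value at most $q^{ae(\delta_1)}$.
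\end{lem}

\pf For $r=1$ this is Casselman's criterion, or \cite{Zel} Proposition 9.5. The general case follows from the geometric lemma of \cite{BZ}. \eop

\subsection{The algebra of characters on compact elements}

Given functions $\Theta_i$ on the separable elements of $\cP_{n_i}$ ($i=1,2$), define $\Theta_1\times\Theta_2$ by
\begin{equation}\label{eq product}
D(P)^{1/2}(\Theta_1\times\Theta_2)(P)=\sum_{P=P_1P_2,\ P_i\in\cP_{n_i}}D(P_1)^{1/2}\Theta_1(P_1)\,D(P_2)^{1/2}\Theta_2(P_2).
\end{equation}
This product is commutative and associative. Van Dijk's formula \cite{vD} says that $\Theta_{\pi_1\times\pi_2}=\Theta_{\pi_1}\times\Theta_{\pi_2}$ on $G_n^c$. Let $\cR_n$ be the complex span of the restrictions to $G_n^c$ of the characters of representations of finite length. Then $\cR:=\mathbf{C}\oplus\bigoplus_{n\geqslant1}\cR_n$ is a graded algebra. Since $\nu=1$ on $G_n^c$, the space $\cR_n$ is spanned by the characters of irreducible tempered representations.

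Let $\cU_n$ be the space of locally constant functions on the whole of $\cP_n$. We also regard them as functions on $G_n^c$.

\begin{lem}\label{lem germs}
Every $\Theta\in\cR_n+\cU_n$ is a linear combination of products $u_1\times\dots\times u_r$ with $u_i\in\cU_{n_i}$ and $n_i\geqslant1$. If $\Theta$ vanishes at all irreducible polynomials, then products with $r\geqslant2$ suffice.
\end{lem}

\pf Let $\Omega\subset\cP_n$ be open and compact. The function $(P_1,\dots,P_r)\mapsto\mathbf{1}_\Omega(P_1\cdots P_r)$ is locally constant on a compact space, so it lies in $\cU_{n_1}\otimes\dots\otimes\cU_{n_r}$. Hence multiplication by $\mathbf{1}_\Omega$ preserves the span of the products with $r$ factors. By compactness, it is enough to prove both claims near a given $P_0\in\cP_n$.

Write $P_0=\prod_iQ_i^{k_i}$ with the $Q_i$ distinct and irreducible. Put $E_i:=F[X]/(Q_i)$ and let $s_i\in E_i$ be the class of $X$. A semisimple element $s$ with characteristic polynomial $P_0$ has centralizer $\prod_iGL_{k_i}(E_i)$. By Hensel's lemma, every $P$ close to $P_0$ is uniquely of the form $\prod_i\mathrm{N}_{E_i/F}(R_i)$ with $R_i\in E_i[X]$ monic and close to $(X-s_i)^{k_i}$. The $R_i$ are the characteristic polynomials of an element of the centralizer that is close to $s$.

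By Harish-Chandra's local expansion (\cite{HC} Theorem 16.2), $\Theta(s\exp Y)$ is, for $Y$ small, a combination of Fourier transforms of nilpotent orbital integrals of the centralizer. This is also true for elements of $\cU_n$, which are constant near $s$. By Howe \cite{How}, these Fourier transforms for $GL_k(E)$ are, up to constants, the germs at $1$ of the characters induced from the trivial representations of the Levi subgroups. Write $D_i$ for the Weyl discriminant over $E_i$. Van Dijk's formula over $E_i$ then shows that, near $P_0$, the function $\prod_iD_i(R_i)^{1/2}\cdot\Theta(P)$ is a combination of the functions
\begin{equation}\label{eq germs}
\prod_i\ \sum_{R_i=\prod_jR_{ij},\ \deg R_{ij}=k_{ij}}\ \prod_jD_i(R_{ij})^{1/2}
\end{equation}
indexed by the families of partitions $k_i=\sum_jk_{ij}$.

Let $u_{ij}$ be the characteristic function of a small compact open neighborhood of $Q_i^{k_{ij}}$. For $P$ close enough to $P_0$, taking norms identifies the factorizations in (\ref{eq germs}) with the factorizations $P=\prod P_{ij}$ such that $u_{ij}(P_{ij})=1$ for all $i,j$. The ratios $D(P)/\prod_iD_i(R_i)$ and $D(P_{ij})/D_i(R_{ij})$ are constant, because they only involve differences of roots that are close to distinct roots of $P_0$. So $\Theta$ agrees near $P_0$ with a combination of the $\times$-products of the $u_{ij}$. This proves the first claim.

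A product with one factor occurs only when $P_0=Q^k$, and it is then constant near $P_0$. The other products vanish at irreducible polynomials. There are irreducible polynomials arbitrarily close to $Q^k$, since the generators over $F$ of a degree $k$ extension of $F[X]/(Q)$ are dense in that extension. Under the hypothesis of the second claim, the constant term is therefore zero. \eop

\begin{prop}\label{prop generators}
We have $\cU_n\subset\cR_n$ for all $n$, and the spaces $\cU_n$ generate the algebra $\cR$.
\end{prop}

\pf By Lemma \ref{lem germs}, only the inclusion needs a proof. We use induction on $n$. Let $u\in\cU_n$ and let $\mathbf{D}$ be a central division algebra of degree $n$ over $F$. Through the reduced characteristic polynomial, $u$ defines a function on $\cO_{\mathbf{D}}^\times$. Its extension by zero is a locally constant class function on the compact group $\mathbf{D}^\times/\varpi^{\mathbf{Z}}$, hence a finite combination of irreducible characters. By the Jacquet--Langlands correspondence \cite{DKV}, some $\Theta\in\cR_n$ agrees with $u$ at all irreducible polynomials. By Lemma \ref{lem germs}, $u-\Theta$ is a combination of products with at least two factors. These lie in $\cR_n$ by the induction hypothesis. \eop

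\subsection{An estimate}

The next lemma is known (see \cite{GO}); we recall the short proof.

\begin{lem}\label{lem integrable}
The matrix coefficients of a tempered representation of $G_n$ are integrable over $O(V)$.
\end{lem}

\pf Let $k$ be the Witt index of $V$. In a Witt basis put
$$a_\lambda:=\mathrm{diag}(\varpi^{\lambda_1},\dots,\varpi^{\lambda_k},1,\dots,1,\varpi^{-\lambda_k},\dots,\varpi^{-\lambda_1}),\qquad\lambda_1\geqslant\dots\geqslant\lambda_k\geqslant0.$$
By the Cartan decomposition, $O(V)=\bigcup_\lambda Ca_\lambda C$ for a compact set $C$, and the volume of $Ca_\lambda C$ is $O(q^{\sum(n-2i)\lambda_i})$. A tempered coefficient is bounded by a multiple of Harish-Chandra's function $\Xi$, up to a logarithmic factor. On $Ca_\lambda C$ it is therefore $O((1+\lambda_1)^cq^{-\sum(n+1-2i)\lambda_i})$ for some $c$ (\cite{Wal1} \S II.1). The series $\sum_\lambda(1+\lambda_1)^cq^{-\sum\lambda_i}$ converges. \eop

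\section{Definition of a distribution for orthogonal pairs}

In this part and the next, $V$ is a quadratic space of dimension $n$, $H:=O(V)$, and we identify $GL(V)$ with $G_n$.

\subsection{Self-dual lattice chains}

Let $\mathcal{B}$ be the reduced building of $GL(V)$, whose vertices are the homothety classes of lattices. Passing to the dual lattice, $L\mapsto L^\sharp$, defines a simplicial isometric involution $\theta$ of $\mathcal{B}$ that commutes with $H$. Let $\Sigma$ be its fixed point set. It is nonempty, closed and convex, hence contractible.

We call $\theta$-stable facets of $\mathcal{B}$ {\it cells}. If $\sigma$ is a cell, then $\sigma\cap\Sigma$ is an open simplex whose vertices are the barycenters of the $\theta$-orbits of vertices of $\sigma$. Let $d(\sigma)$ be its dimension. In this way $\Sigma$ becomes a locally finite simplicial complex, with one simplex for each cell. We write $\sigma'\leqslant\sigma$ if $\sigma'$ is a face of $\sigma$.

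Elements of $H$ have determinant $\pm1$. So the stabilizer $H_\sigma$ of a cell preserves every lattice of the corresponding chain. It is thus compact and open in $H$, and it fixes $\sigma$ pointwise. We may therefore orient the simplices of $\Sigma$ in an $H$-invariant way.

There are finitely many $H$-orbits of cells. Indeed, each vertex of $\Sigma$ comes from a lattice $L$ with $\varpi L^\sharp\subset L\subset L^\sharp$. The Gram matrices of such lattices lie in a compact set of invertible symmetric matrices, and the orbits of $GL_n(\cO)$ on invertible symmetric matrices are open. So these lattices fall into finitely many isometry classes. None of this requires $p\neq2$.

For cells $\sigma$ and $\tau$, choose $x\in\sigma\cap\Sigma$ and $y\in\tau\cap\Sigma$. Let $\sigma\cdot\tau$ be the cell containing $(1-\varepsilon)x+\varepsilon y$ for small $\varepsilon>0$; this is Tits' projection. In an apartment containing $\sigma$ and $\tau$, an affine root has the same sign on $\sigma\cdot\tau$ as on $\sigma$ if it is nonzero on $\sigma$, and the same sign as on $\tau$ otherwise. So $\sigma\cdot\tau$ does not depend on $x$ and $y$. For $\tau'\leqslant\tau$ we get
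\begin{equation}\label{eq Tits}
\sigma\leqslant\sigma\cdot\tau,\qquad\tau'\cdot\tau=\tau,\qquad(\sigma\cdot\tau')\cdot\tau=\sigma\cdot\tau.
\end{equation}

\begin{lem}\label{lem alternating}
Let $x$ be a vertex of $\Sigma$ and $\rho$ a cell. The sum of $(-1)^{d(\sigma)}$ over the cells $\sigma$ with $\sigma\cdot x=\rho$ is $1$ if $\rho=x$ and $0$ otherwise.
\end{lem}

\pf The case $\rho=x$ is clear. Assume that $\rho\neq x$ and that the sum is not empty. In an apartment containing $\rho$ and $x$, the point $x$ then lies in the affine span of the simplex $\rho\cap\Sigma$. Let $I$ be the vertex set of this simplex, let $(x_v)_{v\in I}$ be the barycentric coordinates of $x$, and put $I_0:=\{v;\ x_v\leqslant0\}$. A face $\sigma$ of $\rho$ satisfies $\sigma\cdot x=\rho$ exactly when its vertex set contains $I_0$. We have $I_0\neq I$ because $\sum x_v=1$, and $I_0\neq\emptyset$ because $x\notin\rho$. Hence the alternating sum vanishes. \eop

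\subsection{Congruence subgroups}

Let $\sigma$ be a cell and let $\dots\supsetneq L_i\supsetneq L_{i+1}\supsetneq\dots$ be its lattice chain. For an integer $\ell\geqslant1$ put
$$K^\ell_\sigma:=\{g\in GL(V);\ (g-1)L_i\subset\varpi^\ell L_{i+1}\mbox{ for all }i\}.$$
This is a compact open subgroup normalized by $H_\sigma$. Let $e_\sigma$ be the corresponding idempotent of the Hecke algebra. If $x=(x_1,\dots,x_n)$ is a point of $\sigma$, in the usual coordinates of an apartment, then $K_\sigma^\ell$ consists of the matrices $1+Y$ with $\val(Y_{ij})+x_i-x_j>\ell$ for all $i,j$. In particular $K^\ell_{\sigma'}\subset K^\ell_\sigma$ when $\sigma'\leqslant\sigma$. The following convexity property goes back to \cite{SS}.

\begin{lem}\label{lem idempotents}
For all cells $\sigma$ and $\tau$ we have $e_{\sigma\cdot\tau}\,e_\tau=e_\sigma e_\tau$.
\end{lem}

\pf Put $\rho:=\sigma\cdot\tau$, and take $x\in\sigma$ and $y\in\tau$ in a common apartment. Order the basis so that $y_i-x_i$ is nonincreasing. For $z\in[x,y]$ and $i<j$ we have $x_i-x_j\leqslant z_i-z_j\leqslant y_i-y_j$. So the lower triangular elements of $K_\rho^\ell$ lie in $K_\sigma^\ell$, and the upper triangular ones lie in $K_\tau^\ell$. The Iwahori factorization gives $K_\rho^\ell=K_\sigma^\ell(K_\rho^\ell\cap K_\tau^\ell)$, and the lemma follows. \eop

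\subsection{The distribution}

The elements of $\cR_n$ are locally integrable (\cite{HC} Theorem 16.3). For $\Theta\in\cR_n$ we set
$$J_V^\ell(\Theta):=\sum_{\sigma}\frac{(-1)^{d(\sigma)}}{\vol(H_\sigma K_\sigma^\ell)}\int_{H_\sigma K_\sigma^\ell}\Theta(g)\,dg$$
where $\sigma$ runs over representatives of the $H$-orbits of cells. If $\pi$ has finite length, then
\begin{equation}\label{eq Euler}
J_V^\ell(\Theta_\pi)=\sum_\sigma(-1)^{d(\sigma)}\dim\pi^{H_\sigma K_\sigma^\ell}.
\end{equation}

\section{The spectral side}

\subsection{The statement}

\begin{theo}\label{theo spectral}
For every $\Theta\in\cR_n$ the sequence $J_V^\ell(\Theta)$ is eventually constant. Its limit $J_V(\Theta)$ has the following properties.
\begin{enumerate}
\item[(i)] For every standard module $\pi$ we have $J_V(\Theta_\pi)=m(\pi,V)$.
\item[(ii)] For $\Theta_i\in\cR_{n_i}$ with $n_1+n_2=n$ we have
$$J_V(\Theta_1\times\Theta_2)=\sum_{V_1\oplus V_2\simeq V}J_{V_1}(\Theta_1)J_{V_2}(\Theta_2)$$
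where the sum is over the pairs of isometry classes with $\dim V_i=n_i$.
\end{enumerate}
\end{theo}

\subsection{Tempered representations}

\begin{prop}\label{prop tempered}
Let $\pi$ be an irreducible tempered representation of $G_n$. Then $J_V^\ell(\Theta_\pi)=m(\pi,V)$ for all large $\ell$, and $H_i(H,\pi)=0$ for $i>0$.
\end{prop}

\pf Let $C_*(\Sigma)$ be the complex of oriented chains of $\Sigma$, with $\partial[\tau]=\sum_{\tau'}[\tau:\tau'][\tau']$. Fix $\ell$. The spaces $\bigoplus_{d(\sigma)=i}[\sigma]\otimes\pi^{K_\sigma^\ell}$ form an $H$-stable subcomplex of $C_*(\Sigma)\otimes\pi$. Let $E_*=E_*^\ell$ be its complex of $H$-coinvariants and let $\pr$ be the projection onto $E_*$. The space $E_i$ is the sum of the $\pi^{H_\sigma K^\ell_\sigma}$ over the orbits of cells with $d(\sigma)=i$. So $E_*$ is finite dimensional, and its Euler characteristic is (\ref{eq Euler}). Let $\alpha:E_0\to\pi_H$ be induced by $[x]\otimes v\mapsto v$. We will construct linear maps $k:E_i\to E_{i+1}$ and $s:\pi_H\to E_0$ such that
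\begin{equation}\label{eq homotopy}
\partial k+k\partial=1\ \mbox{ on }E_i\ (i\geqslant1),\qquad\partial k=1-s\alpha\ \mbox{ on }E_0.
\end{equation}

\vspace{1mm}
\noindent{\it An auxiliary complex.} Let $\cD_i$ be the space of families $c=(c_\sigma)$, indexed by all cells, where $c_\sigma$ is an $i$-chain of the closed simplex of $\Sigma$ attached to $\sigma$ and the coefficients of the $c_\sigma$ are uniformly bounded. The componentwise boundary makes $\cD_*$ a complex with an action of $H$.

On each closed simplex, take the average of the cone operators at its vertices. This defines an $H$-equivariant map $\kappa:\cD_i\to\cD_{i+1}$. We have $\partial\kappa c=c$ in two cases: when $c$ is a cycle of positive degree, and when $c$ has degree $0$ and the coefficients of each $c_\sigma$ add up to zero.

For a cell $\tau$, define a chain map $p_\tau:\cD_*\to\cD_*$ by
$$(p_\tau c)_\rho:=\sum_{\sigma\cdot\tau=\rho}c_\sigma.$$
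By (\ref{eq Tits}) this is well defined, and $p_\tau p_{\tau'}=p_\tau$ for $\tau'\leqslant\tau$. Let $\iota_\tau\in\cD_{d(\tau)}$ be the family whose only nonzero component is $[\tau]$, at the index $\tau$. Then $\partial\iota_\tau=p_\tau\sum_{\tau'}[\tau:\tau']\iota_{\tau'}$. Let $b\in\cD_0$ be the $H$-invariant family such that $b_\sigma$ is $(-1)^{d(\sigma)}$ times the average of the vertices of the simplex $\sigma\cap\Sigma$. It is modelled on the support projection $\sum(-1)^{\dim\sigma}e_\sigma$ of \cite{MS}.

We now define elements $\eta_\tau\in\cD_{d(\tau)+1}$, by induction on $d(\tau)$, such that
\begin{equation}\label{eq eta}
\partial\eta_\tau=\begin{cases}\iota_\tau-p_\tau b&\mbox{if }d(\tau)=0,\\ \iota_\tau-p_\tau\sum_{\tau'}[\tau:\tau']\eta_{\tau'}&\mbox{if }d(\tau)\geqslant1.\end{cases}
\end{equation}
We take for $\eta_\tau$ the image under $\kappa$ of the right side, and we check that one of the two cases above applies. If $d(\tau)=0$, the coefficients of each component add up to zero by Lemma \ref{lem alternating}. If $d(\tau)=1$, the boundary of the right side is $\sum_{\tau'}[\tau:\tau']\,p_\tau b=0$. If $d(\tau)\geqslant2$, it is $p_\tau\sum_{\tau',\tau''}[\tau:\tau'][\tau':\tau'']\eta_{\tau''}=0$. So (\ref{eq eta}) holds. By construction $h\eta_\tau=\eta_{h\tau}$ for all $h\in H$.

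\vspace{1mm}
\noindent{\it Pairing with $\pi$.} For $c\in\cD_i$ and $v\in\pi$ put
$$\langle c,v\rangle:=\sum_\sigma\pr(c_\sigma\otimes e_\sigma v)\in E_i.$$
This series converges absolutely. To see this, fix cells $\sigma'\leqslant\sigma$. We have
$$\pr([h\sigma']\otimes e_{h\sigma}v)=\pr([\sigma']\otimes e_\sigma\pi(h)^{-1}v),$$
and the coordinates of this vector are matrix coefficients of $\pi$ evaluated at $h^{-1}$. They are summable over $H/H_\sigma$ by Lemma \ref{lem integrable}, and there are finitely many orbits of pairs $(\sigma',\sigma)$.

Clearly $\partial\langle c,v\rangle=\langle\partial c,v\rangle$ and $\langle hc,\pi(h)v\rangle=\langle c,v\rangle$. If $v\in\pi^{K_\tau^\ell}$, then $\langle\iota_\tau,v\rangle=\pr([\tau]\otimes v)$, and $\langle p_\tau c,v\rangle=\langle c,v\rangle$ by Lemma \ref{lem idempotents}. Now set
$$k(\pr([\tau]\otimes v)):=\langle\eta_\tau,v\rangle\quad(v\in\pi^{K^\ell_\tau}),\qquad s(v):=\langle b,v\rangle\quad(v\in\pi).$$
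By invariance, these formulas define maps on $E_*$ and on $\pi_H$. Pairing (\ref{eq eta}) with $v\in\pi^{K_\tau^\ell}$ gives (\ref{eq homotopy}).

\vspace{1mm}
\noindent{\it Conclusion.} By (\ref{eq homotopy}), $E_*^\ell$ is exact in positive degrees and $\alpha$ induces an injection $H_0(E_*^\ell)\to\pi_H$. Since $\pi_H$ is finite dimensional, $\alpha$ is onto for large $\ell$. This proves the first claim. The space $\Sigma$ is contractible and the stabilizers of cells are compact and open. Hence $C_*(\Sigma)\otimes\pi$ is a projective resolution of the $H$-module $\pi$. Its complex of coinvariants is the direct limit of the $E_*^\ell$, which proves the second claim. \eop

\subsection{Parabolic induction}\label{section Mackey}

This section is an application of Mackey theory along the usual lines (see \cite{BZ}, \cite{BD}, \cite{Off}). Let $\pi_i$ be a representation of $G_{n_i}$ of finite length, with $n_1+n_2=n$. By Witt's theorem, the $H$-orbits of $n_1$-dimensional subspaces $W\subset V$ are classified by the isometry class of $W$, which may be degenerate. There are finitely many of them. The restriction of $\pi_1\times\pi_2$ to $H$ has a finite filtration with one subquotient $I_W$ for each orbit, and $I_W$ is compactly induced from the stabilizer $H_W$.

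Let $R:=W\cap W^\perp$ and $a:=\dim R$. Write $W=R\oplus W_1$ and $W^\perp=R\oplus W_2$. Then $H_W=L_W\ltimes U$, where $U$ is the unipotent radical of the stabilizer of $R$ in $H$ and
$$L_W=GL(R)\times O(W_1)\times O(W_2).$$
The group $L_W$ embeds in the Levi subgroup of type $(a,n_1-a,n_2-a,a)$ of $G_n$ by $(g,h_1,h_2)\mapsto(g,h_1,h_2,{}^tg^{-1})$.

The group $U$ maps onto $\Hom(W_1\oplus W_2,R)$. So its image in $GL(W)\times GL(V/W)$ is the product of the unipotent radicals of types $(a,n_1-a)$ and $(n_2-a,a)$. On $GL(R)$, the square root of the modulus character of the parabolic subgroup of type $(a,n_1-a,n_2-a,a)$ is $|\det|^{n-a}$, and the modulus character of $H_W$ is $|\det|^{n-a-1}$. Both are trivial on the orthogonal factors. Shapiro's lemma and the exactness of $U$-coinvariants now give
\begin{equation}\label{eq Shapiro}
H_i(H,I_W)=H_i(L_W,M_W),\qquad M_W:=\left(r_{a,n_1-a}(\pi_1)\otimes r_{n_2-a,a}(\pi_2)\right)\otimes|\det g|
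\end{equation}
where $r$ denotes the normalized Jacquet functor. A central element of $L_W$ acts trivially on homology. Hence the groups (\ref{eq Shapiro}) all vanish if $z-1$ is invertible on $M_W$ for some central $z\in L_W$.

\begin{prop}\label{prop induction}
Let $\delta_1\times\dots\times\delta_r$ be a standard module and let $1\leqslant j<r$. Put $\pi_1:=\delta_1\times\dots\times\delta_j$ and $\pi_2:=\delta_{j+1}\times\dots\times\delta_r$. Then
$$m(\pi_1\times\pi_2,V)=\sum_{V_1\oplus V_2\simeq V}m(\pi_1,V_1)\,m(\pi_2,V_2).$$
\end{prop}

\pf Suppose $a>0$ and let $z$ be the scalar $\varpi\in GL(R)$. Jacquet modules have finite length, so $z$ satisfies a polynomial equation on $M_W$. By Lemma \ref{lem exponents}, its eigenvalues have absolute value at most $q^{-a(1+e(\delta_j)-e(\delta_{j+1}))}<1$. So $I_W$ has no homology in any degree.

The orbits with $a=0$ are open, and they correspond to the pairs $(V_1,V_2)$ of the statement. By the long exact sequence of homology, $(\pi_1\times\pi_2)_H$ is the direct sum of their contributions $(\pi_1)_{O(V_1)}\otimes(\pi_2)_{O(V_2)}$. \eop

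\subsection{Proof of Theorem \ref{theo spectral}}

Tempered characters span $\cR_n$. So Proposition \ref{prop tempered} shows that $J_V^\ell(\Theta)$ is eventually constant, and that (i) holds for tempered $\pi$. Proposition \ref{prop induction} then gives (ii) for tempered characters, hence in general by bilinearity. Neither side of (i) changes when $\pi$ is twisted by a power of $\nu$, so (i) holds for essentially square-integrable $\pi$. For a general standard module it follows by induction on the number of factors, using (ii) and Proposition \ref{prop induction}. \eop

\section{The geometric side}

\subsection{The statement}

For $\Theta\in\cR_n$ we consider the expression
$$J_{\geom}(\Theta):=\frac{1}{2^n\,n!}\lim_{t\to1}\sum_{\epsilon\in\{\pm1\}^n}D(\epsilon t)^{1/2}\Theta(\epsilon t)$$
where $t$ runs over the diagonal matrices with distinct entries.

\begin{theo}\label{theo geometric}
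The limit exists, and $J_{\geom}$ defines a character of the algebra $\cR$. For every $\Theta\in\cR_n$ we have
$$\sum_{\dim V=n}\gamma(V)J_V(\Theta)=\gamma_0^{\,n}\,J_{\geom}(\Theta).$$
\end{theo}

\subsection{An integral formula for the generators}

Let $H=O(V)$. We call $h\in H$ {\it regular} if its characteristic polynomial is separable. Both components of the algebraic group $O_n$ contain regular elements, so almost every $h\in H$ is regular. The centralizer of a regular $h$ is
$$T_h=\{x\in F[h];\ x\bar{x}=1\}$$
where the involution of $F[h]$ is given by $\bar{h}=h^{-1}$. Put $D^H(h):=|\det(1-\Ad(h))_{\mid\mathrm{Lie}(H)/\mathrm{Lie}(T_h)}|$. Since $\mathrm{Lie}(H)\simeq\bigwedge^2V$, this number depends only on the characteristic polynomial of $h$.

Let $\Gamma_{\elli}(H)$ be the set of conjugacy classes of regular $h$ for which $T_h$ is compact. Give each such $T_h$ the Haar measure of mass $1$. For a small neighborhood $\omega$ of $1$ in $T_h$, the elements $th$ with $t\in\omega$ have centralizer $T_h$ and distinct characteristic polynomials. We use the maps $t\mapsto th$ as measure-preserving charts of $\Gamma_{\elli}(H)$.

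\begin{prop}\label{prop elliptic}
For $u\in\cU_n$ we have
$$J_V(u)=\int_{\Gamma_{\elli}(H)}D^H(h)u(h)\,dh$$
and the integral converges absolutely.
\end{prop}

\pf For $h\in H_\sigma$ and $k\in K_\sigma^\ell$, the characteristic polynomials of $hk$ and $h$ are congruent modulo $\varpi^\ell$. So $u(hk)=u(h)$ for large $\ell$, and
$$J_V(u)=\int_Hu(h)f(h)\,dh,\qquad f:=\sum_\sigma\frac{(-1)^{d(\sigma)}}{\vol(H_\sigma)}\mathbf{1}_{H_\sigma}.$$
For any regular $h$ and small $\omega\subset T_h$, the map $H/T_h\times\omega\to H$, $(x,t)\mapsto xthx^{-1}$, is an open embedding with Jacobian $D^H(th)$. It therefore suffices to show that the orbital integral of $f$ at $h$ is $1$ if $T_h$ is compact and $0$ otherwise.

We follow Kottwitz (\cite{Kot} \S 2). Choose a discrete cocompact subgroup $\Lambda\simeq\mathbf{Z}^c$ of $T_h$. It acts freely on the cells of the subcomplex $\Sigma^h$ of points fixed by $h$. The integral of $\vol(H_\sigma)^{-1}\mathbf{1}_{H_\sigma}(xhx^{-1})$ over $x\in H/\Lambda$ counts the $\Lambda$-orbits of cells of $\Sigma^h$ that are $H$-conjugate to $\sigma$. It is finite because the conjugacy class of $h$ is closed. Hence $\int_{H/\Lambda}f(xhx^{-1})\,dx$ is the Euler characteristic of the finite complex $\Lambda\backslash\Sigma^h$.

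The set $\Sigma^h$ is convex. If $T_h$ is compact, then $\Lambda=1$ and $\Sigma^h$ is nonempty by the Bruhat--Tits fixed point lemma, so the Euler characteristic is $1$. Otherwise $\Lambda\backslash\Sigma^h$ is empty or homotopy equivalent to a torus of dimension $c\geqslant1$, so it is $0$. \eop

\subsection{Summation over quadratic spaces}

\begin{prop}\label{prop cancellation}
For $u\in\cU_n$ we have
$$\gamma_0^{-n}\sum_{\dim V=n}\gamma(V)J_V(u)=\begin{cases}\frac12\left(u(X-1)+u(X+1)\right)&\mbox{if }n=1,\\ N^{-1}u(X^2-1)&\mbox{if }n=2,\\ 0&\mbox{if }n\geqslant3.\end{cases}$$
\end{prop}

\pf By Proposition \ref{prop elliptic}, the sum is an integral over $\bigsqcup_V\Gamma_{\elli}(O(V))$, which is a set of isomorphism classes of pairs $(V,h)$. We group these pairs by their characteristic polynomial $P$.

Fix a polynomial $P$ that occurs, and let $A:=F[X]/(P)$ with the involution $\bar{X}=X^{-1}$. The pairs with characteristic polynomial $P$ are the $(V_c,X)$, where $V_c$ is $A$ with the form $\Tr_{A/F}(cx\bar{y})$ and $c$ runs over the finite group
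$$C_P:=\{c\in A^\times;\ \bar{c}=c\}/\{x\bar{x};\ x\in A^\times\}.$$
They all have the same centralizer $T=\{x\in A;\ x\bar{x}=1\}$. The pairs whose polynomial is close to $P$ are the $(V_c,tX)$ with $c\in C_P$ and $t\in T$ close to $1$. In these coordinates the measure and the function $D^{O(V)}u$ do not depend on $c$. So the contribution of any small neighborhood of $P$ contains the factor $\sum_{c\in C_P}\gamma(V_c)$.

As $T$ is compact, the involution preserves each field factor $E$ of $A$. Both $C_P$ and $\gamma(V_c)$ decompose as products over these factors. Suppose the involution is nontrivial on some $E$, with fixed field $E_0$. The corresponding factor of $C_P$ is $E_0^\times/\mathrm{N}_{E/E_0}(E^\times)$, which has order two. The corresponding factor of $\gamma(V_c)$ is the Weil index of the binary form $2c\,\mathrm{N}_{E/E_0}$ over $E_0$, taken with respect to $\psi\circ\Tr_{E_0/F}$. By (\ref{eq scaling}) over $E_0$, its two values are opposite. Hence $\sum_c\gamma(V_c)=0$.

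There remain the polynomials for which the involution is trivial, namely $X-1$, $X+1$ and $X^2-1$. In these cases $A=F^n$ and $\sum_c\gamma(V_c)=\gamma_0^n$. Moreover $T=\{\pm1\}^n$, so each class is an isolated point of mass $2^{-n}$. Finally $D^{O(V)}(h)$ equals $1$ if $n=1$ and $|2|$ if $n=2$, and $|2|/4=N^{-1}$. \eop

\subsection{End of the proof}

Let $u\in\cU_n$. The function $D^{1/2}u$ is continuous on $G_n^c$. So $J_{\geom}(u)$ exists and equals
$$\frac{1}{2^n\,n!}\sum_\epsilon D(\epsilon)^{1/2}u(\epsilon).$$
Now $D(\epsilon)=0$ whenever $\epsilon$ has two equal entries, which is always the case for $n\geqslant3$. For $n=2$ the two remaining $\epsilon$ have $D(\epsilon)^{1/2}=|2|$. Hence $J_{\geom}(u)$ is the right side of Proposition \ref{prop cancellation}, and Theorem \ref{theo geometric} holds for $u$.

Next, suppose the limit exists for $\Theta_1\in\cR_{n_1}$ and $\Theta_2\in\cR_{n_2}$. The factorizations in (\ref{eq product}) of the characteristic polynomial of $\epsilon t$ correspond to the subsets of $\{1,\dots,n\}$ with $n_1$ elements. After summation over $\epsilon$, the term attached to each subset tends to $2^n\,n_1!\,n_2!\,J_{\geom}(\Theta_1)J_{\geom}(\Theta_2)$. So the limit exists for $\Theta_1\times\Theta_2$, and
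$$J_{\geom}(\Theta_1\times\Theta_2)=J_{\geom}(\Theta_1)J_{\geom}(\Theta_2).$$
By Proposition \ref{prop generators}, $J_{\geom}$ is therefore a well defined character of $\cR$. The map $\Theta\mapsto\sum_V\gamma(V)J_V(\Theta)$ is also a character of $\cR$, by Theorem \ref{theo spectral}(ii) and the multiplicativity of $\gamma$. The two sides of the identity in Theorem \ref{theo geometric} are thus characters that agree on a set of generators. \eop

\section{Applications to a conjecture of Jacquet}

\subsection{A formula for the difference of multiplicities}

\begin{theo}\label{theo formula}
For every standard module $\pi$ of $G_n$, and in particular for every irreducible generic representation, we have
$$m(\pi,V^+)-m(\pi,V^-)=N^{\lfloor n/2\rfloor}J_{\geom}(\Theta_\pi).$$
\end{theo}

\pf Theorems \ref{theo spectral} and \ref{theo geometric} give $\sum_V\gamma(V)m(\pi,V)=\gamma_0^nJ_{\geom}(\Theta_\pi)$. Since $O(aV)=O(V)$, we may apply Lemma \ref{lem Weil} to $\mu(V)=m(\pi,V)$. \eop

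\subsection{Reminder on the metaplectic correspondence}

Let $\widetilde{G}_n$ be the Kazhdan--Patterson double cover of $G_n$ \cite{KP}, with its standard section $\mathbf{s}$. On the diagonal torus its cocycle is $\prod_{i<j}(t_i,t_j')_F$, so $t\mapsto\mathbf{s}(t^2)$ is a homomorphism. The cover splits uniquely over each unipotent subgroup. Let $U$ now be the upper unitriangular group and put $\psi(u):=\psi(\sum u_{i,i+1})$. For a genuine representation $\widetilde{\delta}$ we set $\Wh(\widetilde{\delta}):=\Hom_U(\widetilde{\delta},\psi)$. We use two results from the literature.

The first is the local correspondence of Flicker and Kazhdan (\cite{FK} \S 26; see \cite{Wal3} for the fundamental lemma on which the general case rests, and \cite{Zou2} for a recent account).

\begin{theo}[Flicker--Kazhdan]\label{theo FK}
Every genuine irreducible square-integrable representation $\widetilde{\delta}$ of $\widetilde{G}_n$ lifts to an irreducible square-integrable representation $\delta$ of $G_n$. The representations so obtained are exactly those with $\omega_\delta(-1)=1$. For diagonal $t$ with $t^2$ regular, the character relation defining the lift is
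\begin{equation}\label{eq FK}
D(t^2)^{1/2}\Theta_{\widetilde{\delta}}(\mathbf{s}(t^2))=\frac{N^{\lfloor n/2\rfloor}}{2^n}\sum_{\epsilon\in\{\pm1\}^n}D(\epsilon t)^{1/2}\Theta_\delta(\epsilon t).
\end{equation}
\end{theo}

\noindent The relation is usually written with a sum over $\epsilon$ modulo $\pm1$ and the constant $2d^{-1}|2^n/d|^{-1/2}$, where $d=\gcd(2,n-1)$. This is the same as (\ref{eq FK}) because $N=4|2|^{-1}$. For Theorem \ref{intro Jacquet}, only the positivity of the constant matters.

The second result is the theorem of Rodier and M\oe glin--Waldspurger for covering groups, due to Patel \cite{Pat} (see also \cite{KP} \S I.5). It says that $\dim\Wh(\widetilde{\delta})$ is the coefficient of the regular nilpotent orbit in the expansion of $\Theta_{\widetilde{\delta}}$ at $1$. By \cite{How} and van Dijk's formula, on the diagonal torus $D^{1/2}$ times the Fourier transform of a nilpotent orbital integral equals $n!$ for the regular orbit, and tends to $0$ at the origin for the other orbits. Thus
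\begin{equation}\label{eq Rodier}
\dim\Wh(\widetilde{\delta})=\frac{1}{n!}\lim_{t\to1}D(t^2)^{1/2}\Theta_{\widetilde{\delta}}(\mathbf{s}(t^2)).
\end{equation}
We also need the following fact, whose proof is the classical one for $G_n$.

\begin{lem}\label{lem generic}
If $\widetilde{\delta}$ is a genuine irreducible square-integrable representation, then $\Wh(\widetilde{\delta})\neq0$.
\end{lem}

\pf For $0\leqslant k\leqslant n-1$, let $U_k$ be the standard unipotent radical of type $(n-k,1,\dots,1)$. The coefficients of $\widetilde{\delta}$ are Harish-Chandra--Schwartz functions modulo the center (see \cite{Li} for covering groups). Hence they are integrable over each $U_k$ (\cite{Wal1} Proposition II.4.5). We show by induction on $k$ that $\int_{U_k}f(u)\psi(u)^{-1}du\neq0$ for some coefficient $f$. This is clear for $k=0$.

Let $f$ be such a coefficient for some $k<n-1$. Write $U_{k+1}=C\ltimes U_k$, where $C\simeq F^{n-k-1}$ is the part of $U$ in column $n-k$. The function $c\mapsto\int_{U_k}f(cu)\psi(u)^{-1}du$ on $C$ is locally constant, integrable and nonzero. Its Fourier transform is continuous and nonzero, so it is nonzero at some nontrivial character of $C$. The group $G_{n-k-1}$ permutes these characters transitively, normalizes $U_k$ and fixes $\psi_{\mid U_k}$. A conjugate of $f$ therefore has the required property for $k+1$.

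For $k=n-1$ we get a nonzero Whittaker functional $v\mapsto\int_U\langle\widetilde{\delta}(u)v,v^\vee\rangle\psi(u)^{-1}du$. \eop

\subsection{First application: distinction of generic representations}

\begin{theo}\label{theo Whittaker}
With $\widetilde{\delta}$ and $\delta$ as in Theorem \ref{theo FK}, we have
$$m(\delta,V^+)-m(\delta,V^-)=N^{\lfloor n/2\rfloor}J_{\geom}(\Theta_\delta)=\dim\Wh(\widetilde{\delta})\geqslant1.$$
\end{theo}

\pf The first equality is Theorem \ref{theo formula}. The second follows from (\ref{eq FK}) and (\ref{eq Rodier}). The inequality is Lemma \ref{lem generic}. \eop

\begin{theo}\label{theo Jacquet}
Let $\pi=\delta_1\times\dots\times\delta_r$ be a standard module of $G_n$, for instance an irreducible generic representation. The following are equivalent:
\begin{enumerate}
\item[(i)] $m(\pi,V)\neq0$ for some quadratic space $V$;
\item[(ii)] $\omega_{\delta_i}(-1)=1$ for all $i$;
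\item[(iii)] $m(\pi,V^+)>m(\pi,V^-)$.
\end{enumerate}
\end{theo}

\pf Assume (i). By repeated use of Proposition \ref{prop induction}, each $\delta_i$ is distinguished by some orthogonal group. This group contains $-1$, so (ii) holds.

Assume (ii). Each $\delta_i\nu^{-e(\delta_i)}$ is a lift by Theorem \ref{theo FK}, and it has the same character as $\delta_i$ on compact elements. So $J_{\geom}(\Theta_{\delta_i})>0$ by Theorem \ref{theo Whittaker}. Since $J_{\geom}$ is multiplicative, $J_{\geom}(\Theta_\pi)>0$, and (iii) follows from Theorem \ref{theo formula}. Clearly (iii) implies (i). \eop

\subsection{Second application: Steinberg representations and a nongeneric example}

Let $\chi$ be a unitary character of $F^\times$. Write $\chi_k$ for the character $\chi\circ\det$ of $G_k$ and $\St_n(\chi)$ for the twist of the Steinberg representation by $\chi_n$. In $\cR_n$, the character of $\St_n(\chi)$ is the sum of $(-1)^{n-r}\chi_{n_1}\times\dots\times\chi_{n_r}$ over the ordered partitions $(n_1,\dots,n_r)$ of $n$. Each $\chi_k$ lies in $\cU_k$, so $J_{\geom}(\chi_k)$ is given by Proposition \ref{prop cancellation}. Theorem \ref{theo formula} then yields, for every $p$,
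\begin{equation}\label{eq Steinberg}
1+\sum_{n\geqslant1}\frac{m(\St_n(\chi),V^+)-m(\St_n(\chi),V^-)}{N^{\lfloor n/2\rfloor}}\,x^n=\begin{cases}(1-x+x^2/N)^{-1}&\mbox{if }\chi(-1)=1,\\ (1-x^2/N)^{-1}&\mbox{if }\chi(-1)=-1.\end{cases}
\end{equation}

We use this to show that the criterion of Theorem \ref{theo Jacquet} does not pass to Langlands quotients.

\begin{prop}\label{prop example}
Assume $\chi(-1)=-1$ and put $\delta:=\St_2(\chi)$, so that $\omega_\delta(-1)=1$. The Langlands quotient $\pi$ of $\delta\nu\times\delta\nu^{-1}$ is not distinguished by any orthogonal group.
\end{prop}

\pf By (\ref{eq Steinberg}), $m(\delta,V_1)=1$ if $V_1$ is the hyperbolic plane. If $V_1$ is an anisotropic plane, then $O(V_1)$ is compact, and $\delta$ embeds in $\chi\times\chi$ as a representation of $O(V_1)$. So $m(\delta,V_1)=0$ by Theorem \ref{theo Jacquet}.

Let $\dim V=4$ and $H=O(V)$. We apply \S\ref{section Mackey} to $I:=\delta\nu^{-1}\times\delta\nu$. If $a=1$, the element $-1\in O(W_1)$ acts on $M_W$ by $\chi(-1)=-1$. If $a=2$, the scalar $\varpi\in GL(R)$ acts by $q^2$. So only the open orbits contribute. Hence $m(I,V)$ is $1$ if $V=V^+$ and $0$ otherwise.

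By \cite{Zel} there is an exact sequence $0\to\pi\to I\to\St_4(\chi)\to0$. We have $H_1(H,\St_4(\chi))=0$ by Proposition \ref{prop tempered}, and therefore
$$m(\pi,V)=m(I,V)-m(\St_4(\chi),V).$$
Since $m(\St_4(\chi),V^+)\geqslant1$ by (\ref{eq Steinberg}), it follows that $m(\pi,V)=0$ for every $V$. \eop

\begin{thebibliography}{Wal4}

\bibitem[BZ]{BZ} I.~N. Bernstein, A.~V. Zelevinsky, {\it Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).

\bibitem[BP]{BP} R. Beuzart-Plessis, {\it On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad}, Invent. Math. 214 (2018).

\bibitem[BW]{BW} R. Beuzart-Plessis, C. Wan, {\it A local twisted trace formula for Whittaker induction of coregular symmetric pairs: the geometric side}, arXiv:2312.10845.

\bibitem[BD]{BD} P. Blanc, P. Delorme, {\it Vecteurs distributions $H$-invariants de repr\'esentations induites, pour un espace sym\'etrique r\'eductif $p$-adique $G/H$}, Ann. Inst. Fourier 58 (2008).

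\bibitem[DKV]{DKV} P. Deligne, D. Kazhdan, M.-F. Vign\'eras, {\it Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[Del]{Del} P. Delorme, {\it Constant term of smooth $H_\psi$-spherical functions on a reductive $p$-adic group}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[vD]{vD} G. van Dijk, {\it Computation of certain induced characters of $p$-adic groups}, Math. Ann. 199 (1972).

\bibitem[FK]{FK} Y. Flicker, D. Kazhdan, {\it Metaplectic correspondence}, Publ. Math. IH\'ES 64 (1986).

\bibitem[GO]{GO} M. Gurevich, O. Offen, {\it A criterion for integrability of matrix coefficients with respect to a symmetric space}, J. Funct. Anal. 270 (2016).

\bibitem[Hak]{Hak} J. Hakim, {\it Tame supercuspidal representations of $GL_n$ distinguished by orthogonal involutions}, Represent. Theory 17 (2013).

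\bibitem[HL]{HL} J. Hakim, J. Lansky, {\it Distinguished tame supercuspidal representations and odd orthogonal periods}, Represent. Theory 16 (2012).

\bibitem[HM]{HM} J. Hakim, Z. Mao, {\it Cuspidal representations associated to $(GL(n),O(n))$ over finite fields and $p$-adic fields}, J. Algebra 213 (1999).

\bibitem[HC]{HC} Harish-Chandra, {\it Admissible invariant distributions on reductive $p$-adic groups}, notes by S. DeBacker and P.~J. Sally, Jr., University Lecture Series 16, AMS, 1999.

\bibitem[How]{How} R. Howe, {\it The Fourier transform and germs of characters (case of $Gl_n$ over a $p$-adic field)}, Math. Ann. 208 (1974).

\bibitem[Jac]{Jac} H. Jacquet, {\it Repr\'esentations distingu\'ees pour le groupe orthogonal}, C. R. Acad. Sci. Paris 312 (1991).

\bibitem[KP]{KP} D. Kazhdan, S.~J. Patterson, {\it Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).

\bibitem[Kot]{Kot} R. Kottwitz, {\it Tamagawa numbers}, Ann. of Math. 127 (1988).

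\bibitem[Li]{Li} W.-W. Li, {\it La formule des traces pour les rev\^etements de groupes r\'eductifs connexes II. Analyse harmonique locale}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[MS]{MS} R. Meyer, M. Solleveld, {\it Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).

\bibitem[Off]{Off} O. Offen, {\it On parabolic induction associated with a $p$-adic symmetric space}, J. Number Theory 170 (2017).

\bibitem[Pat]{Pat} S.~P. Patel, {\it A theorem of M\oe glin and Waldspurger for covering groups}, Pacific J. Math. 273 (2015).

\bibitem[Pra]{Pra} D. Prasad, {\it Ext-analogues of branching laws}, Proc. ICM 2018, arXiv:1306.2729.

\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, {\it Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[SS]{SS} P. Schneider, U. Stuhler, {\it Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).

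\bibitem[Tak]{Tak} S. Takeda, {\it On dual groups of symmetric varieties and distinguished representations of $p$-adic groups}, arXiv:2308.15800.

\bibitem[Wal1]{Wal1} J.-L. Waldspurger, {\it La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\bibitem[Wal2]{Wal2} J.-L. Waldspurger, {\it Une formule int\'egrale reli\'ee \`a la conjecture locale de Gross--Prasad}, Compos. Math. 146 (2010).

\bibitem[Wal3]{Wal3} J.-L. Waldspurger, {\it Sur les int\'egrales orbitales tordues pour les groupes lin\'eaires: un lemme fondamental}, Canad. J. Math. 43 (1991).

\bibitem[Wal4]{Wal4} J.-L. Waldspurger, {\it Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).

\bibitem[Wan]{Wan} C. Wan, {\it On multiplicity formula for spherical varieties}, J. Eur. Math. Soc. 24 (2022), arXiv:1905.07066.

\bibitem[WZ]{WZ} C. Wang, J. Zou, {\it Distinction of the Steinberg representation with respect to a symmetric pair}, preprint, 2024.

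\bibitem[Weil]{Weil} A. Weil, {\it Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).

\bibitem[Zel]{Zel} A.~V. Zelevinsky, {\it Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).

\bibitem[Zou1]{Zou1} J. Zou, {\it Supercuspidal representations of $GL_n(F)$ distinguished by an orthogonal involution}, Bull. Soc. Math. France 150 (2022), arXiv:2011.07349.

\bibitem[Zou2]{Zou2} J. Zou, {\it Local metaplectic correspondence and applications}, Math. Z. 305 (2023).

\end{thebibliography}
\end{document}
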